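\documentclass[12pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumerate,mathdots}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title{Boundary effects in pattern-avoiding permutations:\\
Stretched exponential corrections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Madras and Troyka introduced bounded affine permutations in order to remove boundary effects from pattern avoidance. For decreasing patterns these effects change the count by a power of $n$. We show that for a large family of patterns they are far stronger. Suppose that $\tau$ has at least four skew components, and that three consecutive ones are $1,\gamma,1$ with $|\gamma|\ge2$. We prove that the number of $\tau$-avoiding permutations of size $n$ is at most $L(\tau)^n\exp(-cn^{1/3})$, where $L(\tau)$ is the Stanley--Wilf limit, and hence that this sequence is not P-recursive. Up to symmetry, the family contains almost all layered patterns. For an infinite subfamily that begins with $12435$ we also prove the lower bound $L(\tau)^n\exp(-Cn^{5/6}\log n)$, so that the correction is a true stretched exponential. The proofs do not require the value of $L(\tau)$. \vspace{.3pc}

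\noindent\textbf{MSC classes:} 05A05 (primary), 05A16, 60C05
\end{abstract}

\section{Introduction}

The plot of a typical large permutation that avoids $321$ or $4231$ is pinched at two corners of its square. (Terminology is collected in Section \ref{sec.def}.) Madras and Troyka \cite{MT1,MT2} proposed bounded affine permutations as a way to eliminate this pinching, by analogy with periodic boundary conditions in statistical physics. Their motivation came from the canoe-shaped plots of random $4231$-avoiders, and the case that they solved in \cite{MT2} is that of the decreasing patterns. A permutation avoiding $(k{+}1)\cdots 1$ is a union of $k$ increasing sequences. Under periodic boundary conditions these sequences stay far apart, and counting the unions gives the exact asymptotics. In an ordinary permutation they must meet at the corners, and the analogous count exceeds Regev's formula \cite{Re} by a power of $n$. This paper is about the size of that boundary effect for other patterns.

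Numerical work suggests that corrections can be much larger than a power. Conway and Guttmann \cite{CG}, and later with Zinn-Justin \cite{CGZ}, conjectured that
\begin{equation}\label{eq.CG}
 |S_n(4231)|\;\sim\;B\,L(4231)^n\,\mu^{\sqrt n}\,n^{g}\qquad\text{with }0<\mu<1 .
\end{equation}
Clisby, Conway, Guttmann and Inoue \cite{CCGI} found evidence of similar \emph{stretched exponential} factors for many patterns of size five. Such a factor would show that the sequence is not P-recursive, that is, satisfies no linear recurrence with polynomial coefficients. Noonan and Zeilberger \cite{NZ} had conjectured P-recursiveness for every finite set of patterns, and Garrabrant and Pak \cite{GP} refuted this with a very large set. For single patterns of size at least three, B\'ona \cite{Bo22} proved that the generating function is never rational. We know of no published proof of a stretched exponential factor for a single pattern. One difficulty is that the exponential term is itself unknown. For instance, $L(4231)$ lies between $10.271$ and $13.5$ \cite{BBEP}, and the recent improvements in \cite{No,Br} still leave a wide gap.

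\begin{defi}
A pattern is \emph{framed} if it has the form $1\ominus\gamma\ominus1$, where $\gamma$ is skew-indecomposable and $|\gamma|\ge2$.
\end{defi}

The smallest framed pattern is $4231=1\ominus12\ominus1$. Our first main result (Theorem \ref{thm.upper}) says that if $\rho$ is framed and $\tau=\alpha\ominus\rho\ominus\beta$, with $\alpha$ and $\beta$ not both empty, then
\begin{equation}\label{eq.intro1}
 |S_n(\tau)|\;\le\;L(\tau)^n\exp(-cn^{1/3})\qquad\text{for all large }n .
\end{equation}
Consequently $|S_n(\tau)|$ is not P-recursive. This covers at least $(1-o(1))(k-3)!$ patterns of size $k$ and, after reversal, all but an exponentially small fraction of the layered patterns. Our second main result (Theorem \ref{thm.two}) adds a lower bound for an infinite subfamily. For its smallest member, written in the customary orientation, we obtain
\begin{equation}\label{eq.intro2}
 \exp(-Cn^{5/6}\log n)\;\le\;\frac{|S_n(12435)|}{\bigl(1+\sqrt{L(1324)}\,\bigr)^{2n}}\;\le\;\exp(-cn^{1/3}).
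\end{equation}

The upper bound comes from a competition that involves the following quantity.

\begin{defi}
The \emph{width} of $\pi\in S_n$ is $W(\pi)=\max_t|\{i\le t:\pi(i)>t\}|$.
\end{defi}

A permutation avoiding $\alpha\ominus\rho$ consists of a $\rho$-avoiding part and a second part that must pass above it. If the first part has width $w$, then the second has to make a detour between the two corners, at a cost of $\exp(-cw^2/n)$. The key to (\ref{eq.intro1}) is that narrowness is also expensive: for framed $\rho$, having width at most $w$ costs $\exp(-cn/w)$ (Theorem \ref{thm.narrow}). The two costs balance at $w=n^{2/3}$. For $321$, by contrast, narrowness costs only about $\exp(-cn/w^2)$, and no stretched exponential results.

Balances of this kind are familiar from compressed random walks \cite{BGJL}. We also use the greedy staircase decomposition that Bevan, Brignall, Elvey Price and Pantone \cite{BBEP} introduced for $1324$, the red--blue colourings of \cite{Bo07,CJS,JV}, and a version of the staircase construction of Albert, Pantone and Vatter \cite{APV}. The three-point insertion in Section \ref{sec.narrow} is a relative of the inflations used by B\'ona \cite{Bo26} to separate Stanley--Wilf limits. Here it is placed across the seam between two staircases, which lets us bound a subexponential term.

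We do not prove (\ref{eq.intro1}) for $4231$ itself, and we do not settle the conjecture of \cite{MT1,MT2} on the growth rate of bounded affine permutations. For $4231$ we prove a stretched exponential lower bound, and we show that a stretched exponential upper bound follows if the canoe typically has width at most $n^\theta$ for some $\theta<1$ (Theorem \ref{thm.lower} and Corollary \ref{cor.canoe}). That hypothesis is a quantitative form of Troyka's conjecture on limit shapes; see \cite{BFW}.

\subsection{Definitions and notation}\label{sec.def}

We identify a permutation $\pi$ of $[n]=\{1,\ldots,n\}$ with its set of points $(i,\pi(i))$, whose coordinates are called \emph{position} and \emph{value}. We write $S_n$ for the set of these permutations and $S_n(\tau)$ for those in which no set of points has the relative order of $\tau$. An \emph{inversion} is a pair of points of which one is northwest of the other.

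The sum $\sigma\oplus\kappa$ places $\sigma$ southwest of $\kappa$, and the skew sum $\sigma\ominus\kappa$ places $\sigma$ northwest of $\kappa$. A nonempty permutation is \emph{sum-indecomposable} (\emph{skew-indecomposable}) if it is not a sum (skew sum) of two nonempty permutations. The \emph{skew components} of a permutation are its skew-indecomposable skew summands. A permutation that begins with its maximum or ends with its minimum is sum-indecomposable. If $\tau$ is sum-indecomposable, then sums of $\tau$-avoiders avoid $\tau$; so $|S_n(\tau)|$ is nondecreasing when $|\tau|\ge2$. A \emph{layered} permutation is a sum of decreasing permutations, its \emph{layers}.

We use the following known results. Short proofs of (R2) and (R3) are in \cite{APV}.
\begin{enumerate}[(R1)]
\item The limit $L(\tau)=\lim_n|S_n(\tau)|^{1/n}$ exists and is finite, and $|S_n(\tau)|\le L(\tau)^n$ for every $n$ \cite{Arr,MaT}.
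\item For nonempty $\alpha$ and $\beta$ we have $\sqrt{L(\alpha\ominus1\ominus\beta)}=\sqrt{L(\alpha\ominus1)}+\sqrt{L(1\ominus\beta)}$ \cite[Thm.\ 4.2]{Bo07}.
\item If $\kappa$ is sum-indecomposable, then $L(1\ominus\kappa)$ and $L(\kappa\ominus1)$ are at least $(1+\sqrt{L(\kappa)})^2$ \cite[Thm.\ 5.5]{Bo05}.
\item For all $a$, $\sigma$ and $n$, we have $|S_n((12\cdots a)\ominus\sigma)|=|S_n((a\cdots21)\ominus\sigma)|$, and likewise with the monotone summand placed last \cite{BWX}.
\end{enumerate}
Let $h(x)=-x\log x-(1-x)\log(1-x)$, so that $\sum_{j\le xn}\binom nj\le e^{h(x)n}$ for $0<x\le1/2$. The letters $c$ and $C$ denote positive constants that depend only on the pattern and may change from line to line.

\section{Patterns with a framed block: Enumeration}

This section proves the upper bound.

\begin{thm}\label{thm.upper}
Let $\rho$ be framed, and let $\tau=\alpha\ominus\rho\ominus\beta$, where $\alpha$ and $\beta$ are not both empty. Then there is a $c>0$ such that
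\[ |S_n(\tau)|\;\le\;L(\tau)^n\exp(-cn^{1/3})\qquad\text{for all large }n. \]
\end{thm}

\begin{cor}\label{cor.prec}
For $\tau$ as in Theorem \ref{thm.upper}, the sequence $|S_n(\tau)|$ is not P-recursive.
\end{cor}

\begin{proof}
Let $F(z)=\sum_n|S_n(\tau)|z^n$ and $z_0=1/L(\tau)$, and suppose that the sequence is P-recursive. Then $F$ is D-finite, with integer coefficients and a positive radius of convergence, so it is a $G$-function. By the Andr\'e--Chudnovsky--Katz theorem (see \cite{An,FR}), for $z$ just below $z_0$ the function $F$ is a finite sum of terms $(z_0-z)^a\log^b(z_0-z)\,f(z)$, with $a$ rational, $b$ a nonnegative integer, and $f$ holomorphic at $z_0$. Expand each $f$ in powers of $z_0-z$ and collect terms.

Suppose that a term with $b>0$, or with an exponent that is not a nonnegative integer, remains. Then the dominant such term makes some derivative of $F$ unbounded as $z\uparrow z_0$, which Theorem \ref{thm.upper} forbids. So $F$ is analytic at $z_0$, contrary to Pringsheim's theorem.
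\end{proof}

\begin{cor}
Let $\tau$ be layered, with layer sizes $(\ell_1,\ldots,\ell_r)$ not of the form $(1,\ell,1)$. Suppose that $\ell_i\ge2$ for some $1<i<r$, and that each of the layers $i-1$ and $i+1$ is a singleton or an end layer. Then the conclusions of Theorem \ref{thm.upper} and Corollary \ref{cor.prec} hold for $\tau$. This includes all but an exponentially small fraction of the layered patterns of size $k$.
\end{cor}

\begin{proof}
The reverse of $\tau$ is a skew sum of increasing permutations. By (R4) we may break its first and last components into singletons, and Theorem \ref{thm.upper} applies to the result. Layered patterns of size $k$ correspond to binary words of length $k-1$, in which a $1$ marks the end of a layer. The hypothesis holds whenever the word contains the factor $11011$.
\end{proof}

The main work is the following estimate, which concerns $\rho$ alone.

\begin{thm}\label{thm.narrow}
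Let $\rho$ be framed. There are constants $c,C>0$ such that for all $n\ge1$ and all real $w\ge1$,
\[ |\{\pi\in S_n(\rho):W(\pi)\le w\}|\;\le\;Cn^2L(\rho)^n\exp(-cn/w). \]
\end{thm}

\subsection{The setup}

Fix a framed pattern $\rho=1\ominus\gamma\ominus1$, and write
\[ \Lambda=L(\rho),\qquad\rho^+=1\ominus\gamma,\qquad\rho^-=\gamma\ominus1 . \]
The patterns $\rho^\pm$ are sum-indecomposable and have size at least three.

\begin{defi}
A \emph{staircase} with $m$ \emph{cells} is a permutation together with a partition of its points into sets $C_1,\ldots,C_m$, possibly empty, such that
\begin{enumerate}[(i)]
\item $C_i$ lies to the left of $C_{i+1}$ if $i$ is odd, and below $C_{i+1}$ if $i$ is even;
\item $C_i$ lies southwest of $C_j$ whenever $j\ge i+2$.
\end{enumerate}
It is \emph{admissible} if the permutation avoids $\rho$, the odd cells avoid $\rho^+$, and the even cells avoid $\rho^-$. For $0\le i\le m$, \emph{strip $i$} is the set $C_i\cup C_{i+1}$, where $C_0=C_{m+1}=\emptyset$. It is ordered by position if $i$ is even and by value if $i$ is odd.
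\end{defi}

The cells are arranged as follows.
\[ \begin{array}{cccc} &&C_5&\iddots\\ &C_3&C_4&\\ C_1&C_2&& \end{array} \]
The even strips list all the points from left to right, and the odd strips list them from bottom to top. Thus any choice of linear orders on the strips defines a staircase. A staircase is also determined by its permutation and its cell sizes.

Given $\pi\in S_n(\rho)$, we form its \emph{greedy staircase} by removing $C_1,C_2,\ldots$ in turn until no points remain. For odd $i$, the cell $C_i$ is the longest initial segment by position of the remaining points that avoids $\rho^+$. For even $i$, it is the longest initial segment by value that avoids $\rho^-$. The next lemma extends the decomposition in \cite{BBEP}.

\begin{lemma}\label{lem.greedy}
The greedy staircase is an admissible staircase with nonempty cells. For $i\ge2$, its strip $i$ begins with a point of $C_i$.
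\end{lemma}

\begin{proof}
Suppose that points remain after $C_i$ is removed. If $i$ is even, let $u$ be the lowest of them. Then $C_i\cup\{u\}$ contains an occurrence of $\rho^-$ with highest point $u$, and this occurrence lies to the right of $C_{i-1}$. A point of $C_{i-1}$ above $u$ would extend it to $\rho$. So $C_{i-1}$ lies below all cells after $C_i$.

If $i$ is odd, let $u$ be the leftmost remaining point. It is the last point of an occurrence of $\rho^+$ in $C_i\cup\{u\}$, and in the same way $C_{i-1}$ lies to the left of all cells after $C_i$. The other relations in (i) and (ii) hold by construction.

In both cases $u$ forms an inversion with a point of $C_i$, so (ii) gives $u\in C_{i+1}$. By its choice, $u$ is the first point of strip $i+1$.
\end{proof}

\begin{lemma}\label{lem.occ}
Consider a staircase whose odd cells avoid $\rho^+$ and whose even cells avoid $\rho^-$. Every occurrence of $\rho$ lies in one strip, and it consists of a part $T$ in the odd cell and a part $B$ in the even cell. Each part is sum-indecomposable and has at least two points. The first point of the occurrence is in $T$, and neither part wholly precedes the other in the order of the strip.
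\end{lemma}

\begin{proof}
The first and last points of the occurrence form an inversion, so they lie in a common strip. The other points are in the rectangle that these two span. They therefore lie in that strip, and in any cell that contains both end points. No cell contains $\rho$, so the end points lie in different cells. By (i), the first is in the odd cell.

Now $T$ begins with its maximum and $B$ ends with its minimum, so both are sum-indecomposable. If $|T|=1$ then $B$ is an occurrence of $\rho^-$, and if $|B|=1$ then $T$ is an occurrence of $\rho^+$. Both are excluded. Finally, if one part wholly preceded the other, then $T$ would lie northwest of $B$. Deleting the end points would then write $\gamma$ as a skew sum of two nonempty permutations.
\end{proof}

The \emph{concatenation} of staircases $X_1,\ldots,X_k$, each with $m$ cells, is the staircase whose strip $i$ consists of strip $i$ of $X_1$, then strip $i$ of $X_2$, and so on. Each of its cells is the sum of the corresponding cells of the factors.

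\begin{lemma}\label{lem.concat}
A concatenation of admissible staircases is admissible.
\end{lemma}

\begin{proof}
The cells avoid the required patterns because $\rho^\pm$ are sum-indecomposable. By Lemma \ref{lem.occ}, each part of an occurrence of $\rho$ lies in a single factor. Neither part wholly precedes the other, so both lie in the same factor, which is impossible.
\end{proof}

\subsection{Narrow permutations}\label{sec.narrow}

We first show that every cell of the greedy staircase costs a constant factor, no matter how large the cell is. Let $\vartheta=(1+\Lambda^{-3})^{-1/2}<1$.

\begin{prop}\label{prop.many}
The number of $\pi\in S_n(\rho)$ whose greedy staircase has $m$ cells is at most $(n+1)^2\Lambda^n\vartheta^{m-4}$.
\end{prop}

\begin{proof}
By (R1) we may assume $m\ge5$. Fix $n_1$ and $n_2$, and let $\mathcal X$ be the set of greedy staircases with $n$ points and $m$ cells such that $|C_1|=n_1$ and $|C_2|=n_2$. Let $I$ be the set of even integers $i$ with $4\le i\le m-1$. Then $|I|\ge(m-4)/2$, so it suffices to show that
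\begin{equation}\label{eq.goal}
 |\mathcal X|\,\Lambda^{-n}(1+\Lambda^{-3})^{|I|}\;\le\;1 .
\end{equation}

For $X\in\mathcal X$ and $i\in I$, the \emph{insertion at $i$} adds a point $v$ to $C_i$ and two points $e,f$ to $C_{i+1}$, as follows.
\begin{itemize}
\item In strip $i-1$, the point $v$ is placed immediately after the original first point. That point belongs to $C_{i-1}$ by Lemma \ref{lem.greedy}.
\item At the start of strip $i$ we place $e,v,f$, in this order.
\item At the start of strip $i+1$ we place $f,e$, in this order.
\end{itemize}
This turns $C_i$ into $1\oplus C_i$ and $C_{i+1}$ into $21\oplus C_{i+1}$. Insertions may be made at any subset of $I$.

The result is admissible. Indeed, its cells avoid the required patterns, so Lemma \ref{lem.occ} applies. It shows that no occurrence of $\rho$ uses a point $v$. It also shows that an occurrence using $e$ or $f$ has $T=\{e,f\}$. Since $e$ is then the leftmost and highest point of the occurrence, some point of $B$ must lie between $e$ and $f$ in strip $i$ or strip $i+1$. The only such point is $v$. So an occurrence can use only original points, and there is none.

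Now choose $k$ members of $\mathcal X$, make any insertions in each, and concatenate them. By Lemma \ref{lem.concat} we obtain an admissible staircase $Y$. We claim that $Y$ determines all the choices. Call a cell of $Y$ \emph{resolved} once we know, for each of its points, which factor it comes from and whether it was inserted. Cells $1$ and $2$ are resolved, because they have $n_1$ and $n_2$ points in each factor and none was inserted.

Suppose that cell $i<m$ is resolved, where $i=2$ or $i\ge3$ is odd. In strip $i$, each factor begins with a point of cell $i$. So we can assign the points of cell $i+1$ to their factors. If $i=2$ or $i+1=m$, then this cell has no inserted points and is resolved.

Otherwise $i+1\in I$. For a given factor, let $u$ be the first point of its cell $i+1$ in strip $i+1$. If the factor has no insertion at $i+1$, then its portion of the strip begins at $u$. Since every inversion of cell $i+2$ lies within one factor, $u$ does not lie between the points of such an inversion. If the factor has an insertion at $i+1$, then $u=v$, and $u$ does lie between the points of the inversion $\{e,f\}$. We can therefore tell which case holds, and in either case we know where the factor begins in strip $i+1$. So cells $i+1$ and $i+2$ are resolved, and the claim follows by induction.

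Let $K=k(n+3|I|)$. A permutation of size $N$ underlies at most $(N+1)^m$ staircases with $m$ cells. Summing $\Lambda^{-|Y|}$ over all choices and using (R1), we get
\[ \Bigl(|\mathcal X|\,\Lambda^{-n}(1+\Lambda^{-3})^{|I|}\Bigr)^k\;\le\;\sum_{N\le K}(N+1)^m|S_N(\rho)|\Lambda^{-N}\;\le\;(K+1)^{m+1}. \]
Taking $k$th roots and letting $k\to\infty$ gives (\ref{eq.goal}).
\end{proof}

Next we show that narrow permutations with few cells are exponentially rare.

\begin{prop}\label{prop.few}
There are $\delta,c>0$ such that, for every $w\ge1$, at most $\Lambda^ne^{-cn}$ permutations in $S_n(\rho)$ have width at most $w$ and a greedy staircase with at most $\delta n/w$ cells.
\end{prop}

\begin{proof}
Let $\lambda=\max\{L(\rho^+),L(\rho^-)\}$, so that $\lambda<\Lambda$ by (R3). Let $\delta\le1/2$, and suppose that there are $m\le\delta n/w$ cells. There are at most $e^{h(\delta)n}$ choices for the list of cell sizes $s_1,\ldots,s_m$. By (R1), there are then at most $\lambda^n$ choices for the patterns of the cells.

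It remains to specify how $C_i$ and $C_{i+1}$ are interleaved in strip $i$. Let $t=s_1+\cdots+s_i$, and suppose that $i$ is even; for odd $i$, exchange positions and values. The strip occupies the positions in $(t-s_i,\,t+s_{i+1}]$, and a point of the strip lies in $C_i$ exactly when its value is at most $t$. At most $w$ points have position at most $t$ and value above $t$, and equally many have position above $t$ and value at most $t$. So the interleaving differs in at most $2w$ places from the one in which all of $C_i$ comes first.

The strips have $2n$ places in total, and at most $2wm\le2\delta n$ of them are exceptional in this sense. Hence there are at most $e^{2h(\delta)n}$ choices for the interleavings. The total is at most $(\lambda e^{3h(\delta)})^n$, and we choose $\delta$ so that $\lambda e^{3h(\delta)}<\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.narrow}]
Sum the bound of Proposition \ref{prop.many} over $m>\delta n/w$, and add the bound of Proposition \ref{prop.few}.
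\end{proof}

\subsection{The asymptotic upper bound}

We now compute the cost of the detour. Let $\sigma=\alpha'\ominus1$ and $\kappa=1\ominus\beta'$, with $\alpha'$ and $\beta'$ nonempty, and let $\tau=\alpha'\ominus1\ominus\beta'$. By (R2), the numbers
\[ p=\sqrt{L(\kappa)/L(\tau)}\qquad\text{and}\qquad q=\sqrt{L(\sigma)/L(\tau)} \]
are positive and add up to $1$. Let $P$ and $V$ be independent random subsets of $[n]$, each containing every element independently with probability $p$. Put
\[ D=\max_{t\in[n]}\max\bigl\{\,\bigl||P\cap[t]|-pt\bigr|,\ \bigl||V\cap[t]|-pt\bigr|\,\bigr\}. \]
Hoeffding's inequality \cite{Ho} and a union bound give
\begin{equation}\label{eq.hoef}
 \Pr(D\ge x)\;\le\;4n\exp(-2x^2/n)\qquad(x\ge0).
\end{equation}

\begin{lemma}\label{lem.detour}
For every $n\ge1$,
\[ \frac{|S_n(\tau)|}{L(\tau)^n}\;\le\;\sum_{j=0}^n\frac{|S_{n-j}(\sigma)|}{L(\sigma)^{n-j}}\sum_{b\in S_j(\kappa)}L(\kappa)^{-j}\,\Pr\bigl(|P|=|V|=j,\ D\ge qW(b)/2\bigr). \]
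\end{lemma}

\begin{proof}
Given $\pi\in S_n(\tau)$, colour a point blue if an occurrence of $\alpha'$ lies northwest of it, and red otherwise. The red points avoid $\sigma$, the blue points avoid $\kappa$, and no red point lies southeast of a blue point. The permutation is determined by the red pattern, the blue pattern $b$, and the sets $P$ and $V$ of blue positions and blue values. If $b$ has size $j$, then
\[ L(\tau)^{-n}=L(\sigma)^{-(n-j)}L(\kappa)^{-j}\,(p^jq^{n-j})^2, \]
and the last factor is the probability of the pair $(P,V)$. It remains to show that this pair satisfies $D\ge qW(b)/2$.

Assume $W(b)\ge1$. For some $t$, there are $W(b)$ indices $i\le t$ with $b(i)>t$. The one with the largest value satisfies $d:=b(i)-i\ge W(b)$. Let $(x,y)$ be the corresponding blue point of $\pi$. There are $y-b(i)$ red points below it and $x-i$ red points to its left. Every red point below it is to its left, so $y-x\le d$. Therefore
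\[ d=|V\cap[y]|-|P\cap[x]|\;\le\;p(y-x)+2D\;\le\;pd+2D, \]
which gives $D\ge qd/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.upper}]
Rotation by $180^\circ$ preserves framedness and exchanges the roles of $\alpha$ and $\beta$, so we may assume that $\alpha$ is nonempty.

First suppose that $\beta$ is empty. Apply Lemma \ref{lem.detour} with $\sigma=\alpha\ominus1$ and $\kappa=\rho$, and bound the ratio involving $\sigma$ by $1$, using (R1). We split the remaining sum into three parts.
\begin{itemize}
\item By (R1), the terms with $j<pn/2$ contribute at most $\Pr(|P|<pn/2)\le e^{-p^2n/2}$.
\item By Theorem \ref{thm.narrow}, the terms with $j\ge pn/2$ and $W(b)\le n^{2/3}$ contribute at most $Cn^3\exp(-cn^{1/3})$.
\item By (R1) and (\ref{eq.hoef}), the terms with $W(b)>n^{2/3}$ contribute at most $4n(n+1)\exp(-q^2n^{1/3}/2)$.
\end{itemize}
This proves the theorem for $\alpha\ominus\rho$.

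If $\beta$ is nonempty, apply Lemma \ref{lem.detour} with $\sigma=\alpha\ominus\rho$ and $\kappa=1\ominus\beta$. By (R1), the inner sum is at most $\Pr(|P|=j)$. The terms with $n-j<qn/2$ contribute at most $e^{-q^2n/2}$. In all other terms, the ratio involving $\sigma$ is at most $\exp(-cn^{1/3})$ by the case just proved.
\end{proof}

\section{The asymptotic lower bound}

This section concerns patterns built from $4231$. Section \ref{sec.over} states the results and outlines the argument. Section \ref{sec.stacks} describes the cells as stacks, and Section \ref{sec.proofs} contains the proofs.

\subsection{Overview and statement of the main result}\label{sec.over}

\begin{thm}\label{thm.two}
Let $\tau=1\ominus\gamma_1\ominus1\ominus\gamma_2\ominus1\ominus\cdots\ominus\gamma_r\ominus1$, where $r\ge2$, each $\gamma_i$ is either empty or $12$, and not all $\gamma_i$ are empty. Then for all large $n$,
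\[ \exp(-Cn^{5/6}\log n)\;\le\;\frac{|S_n(\tau)|}{L(\tau)^n}\;\le\;\exp(-cn^{1/3}). \]
\end{thm}

The smallest examples are $53421$ and $54231$. The first is the reverse of $12435$, so the theorem and (R2) give (\ref{eq.intro2}). The upper bound is a case of Theorem \ref{thm.upper}, and the lower bound rests on the following estimate. For the rest of the paper $\rho=4231$ and $\Lambda=L(4231)$.

\begin{thm}\label{thm.lower}
For all $n\ge2$ we have $|S_n(4231)|\ge\Lambda^n\exp(-Cn^{4/5}\log n)$.
\end{thm}

Combining this with Theorem \ref{thm.narrow} relates the shape of the canoe to the conjecture (\ref{eq.CG}).

\begin{cor}\label{cor.canoe}
Let $\pi$ be a uniformly random member of $S_n(4231)$.
\begin{enumerate}[(a)]
\item For some $c>0$, we have $W(\pi)\ge cn^{1/5}/\log n$ with probability tending to $1$.
\item Suppose that $0<\theta<1$, and that $W(\pi)\le n^\theta$ with probability at least $1/2$ for all large $n$. Then $|S_n(4231)|\le\Lambda^n\exp(-cn^{1-\theta})$ for all large $n$.
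\end{enumerate}
\end{cor}

\begin{proof}
Divide the bound of Theorem \ref{thm.narrow} by $|S_n(4231)|$. This gives (b) directly, and (a) with the help of Theorem \ref{thm.lower}.
\end{proof}

To prove Theorem \ref{thm.lower}, we bound the number of very large avoiders in terms of the number of avoiders of one fixed size. There are three steps.
\\
\underline{Step 1}. We pass to staircases with a bounded number of cells.
\\
\underline{Step 2}. We cut such a staircase into small pieces, called slabs, that run through all the cells. A point may have its two coordinates in different pieces. Each of these coordinates is recorded as an unlabelled mark.
\\
\underline{Step 3}. We assemble a fixed number of slabs into a new avoider by pairing up their marks in a different way.

\subsection{Stacks and slabs}\label{sec.stacks}

A point of $C_j$ appears in two strips. We call its appearance in strip $j$ its \emph{push} and its appearance in strip $j-1$ its \emph{pop}, and we refer to both as \emph{letters}. For $x',x\in C_j$, say that $x'$ \emph{covers} $x$ if $x'$ precedes $x$ in strip $j$ and follows $x$ in strip $j-1$.

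\begin{lemma}\label{lem.uniform}
A staircase is admissible if and only if the following two conditions hold for every $j$.
\begin{enumerate}[(S1)]
\item If two points of $C_j$ cover a common point, then one of them covers the other.
\item There are no $x'$ covering $x$ in $C_j$ and $y'$ covering $y$ in $C_{j+1}$ that appear in strip $j$ in the order $y<x'<y'<x$.
\end{enumerate}
\end{lemma}

\begin{proof}
In an odd cell, $x'$ covers $x$ when it lies southeast of $x$, so (S1) says that the cell avoids $312=\rho^+$. In an even cell, $x'$ covers $x$ when it lies northwest of $x$, so (S1) says that the cell avoids $231=\rho^-$.

Given (S1), Lemma \ref{lem.occ} shows that an occurrence of $4231$ consists of one inversion from each of two adjacent cells. For even $j$ the order in (S2) lists the entries $4,2,3,1$ by position. For odd $j$ it lists the entries $1,2,3,4$ by value.
\end{proof}

These conditions do not involve the parity of $j$, so we may shift the indices of the cells by any integer.

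Condition (S1) is Knuth's criterion \cite[Sec.\ 2.2.1]{Kn} for the two orders of a cell to be realized by a stack. That is, the pushes and pops of $C_j$ can be merged, in exactly one way, into a \emph{stack word} in which each pop removes the most recently pushed point still present. In this word, $x'$ covers $x$ exactly when $x$ is pushed and popped while $x'$ is on the stack.

Consider strip $0$, the stack word of $C_1$, strip $1$, the stack word of $C_2$, and so on. Each of these orders meets the earlier ones only in the pushes, or only in the pops, of one cell, and it agrees with them there. So they can be merged one at a time into a single linear order on all the letters. We call this a \emph{schedule} of the staircase.

\begin{defi}
A \emph{slab} is an admissible staircase with $m$ cells, together with any number of indistinguishable \emph{marks} inserted into its strips $0,\ldots,m$. We require that no mark lie between two points of which one covers the other. The \emph{length} of a slab is its total number of letters and marks.
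\end{defi}

From now on we fix $m\ge2$ and put $s=m^3$. Let $B_m$ be the number of slabs of length at most $s$. Let $\Lambda_m$ be the upper growth rate, with respect to the number of points, of the admissible staircases with $m$ cells.

\subsection{Proofs of the lower bounds}\label{sec.proofs}

\begin{lemma}\label{lem.step1}
We have $\Lambda\le4^{1/m}\Lambda_m$.
\end{lemma}

\begin{proof}
Let $0<\epsilon<1/2$. By Proposition \ref{prop.many}, all but a vanishing fraction of the members of $S_N(4231)$ have at most $\epsilon N$ greedy cells. Take one of these. For some residue modulo $m$, the strips with indices in that class contain at most $2N/m$ letters in total. Forget how the two cells are interleaved in each of these strips. The staircase then falls apart into admissible staircases with at most $m$ cells each. We shift their indices, pad them with empty cells, and concatenate them.

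The original permutation is determined by this concatenation, the residue, the list of cell sizes, and the forgotten interleavings. Hence $\Lambda\le e^{h(\epsilon)}4^{1/m}\Lambda_m$. Now let $\epsilon\to0$.
\end{proof}

\begin{lemma}\label{lem.step2}
We have
\[ \log\Lambda_m\;\le\;\Bigl(1+\frac2m\Bigr)\frac{2\log B_m}{s}+O\Bigl(\frac{\log m}{m}\Bigr). \]
\end{lemma}

\begin{proof}
Take an admissible staircase with $m$ cells and $N$ points. We first shorten the runs of consecutive pushes and of consecutive pops in its stack words.

Let $x\in C_j$, and let $f$ be the first point of $C_j$ popped after the push of $x$. Then either $f=x$ or $x$ covers $f$. Add a new point to $C_j$, with its push immediately before that of $x$ in strip $j$ and its pop immediately before that of $f$ in strip $j-1$. In the stack word, the new push and pop appear together just before the push of $x$, so (S1) is preserved. The new point covers nothing, and every point that covers it also covers $x$ and $f$. In any violation of (S2) it could therefore be replaced by $x$ or by $f$. So (S2) is preserved as well. Symmetrically, we can add a point just after any pop.

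By adding at most $2N/m$ points in this way, we arrange that every run has length at most $m+1$. The original staircase is recovered by naming the added points, for which there are at most $e^{2h(1/m)N}$ possibilities.

Now choose a schedule of the enlarged staircase and cut it into segments of $s$ letters, the last possibly shorter. Fix a segment. The points with both letters in the segment form an admissible staircase $M$. Call the other letters of the segment \emph{loose}. A loose pop is \emph{good} if its point covers a point popped before the segment. A loose push is \emph{good} if its point covers a point pushed after the segment. The remaining loose letters are \emph{bad}. We make three observations.
\begin{enumerate}[(a)]
\item Each cell has at most $m+1$ bad pops. Indeed, their points were pushed in the run of pushes that ends the stack word before the segment. Likewise each cell has at most $m+1$ bad pushes.
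\item No good letter lies between two points of $M$ of which one covers the other. Suppose that one did. If the two points belong to the same cell as the letter, then the covering point is on the stack when the letter occurs. It therefore covers the letter's point, and the letter is not loose. If they belong to the other cell of the strip, then together with the letter's point and the point that makes it good they violate (S2).
\item In each strip, the good pops precede the good pushes. A good push before a good pop would violate (S2), together with the two points that make them good.
\end{enumerate}

By (b), regarding the good letters as marks turns $M$ into a slab of length at most $s$. Record this slab. For each strip, record also how many of its marks are pops; by (c) this tells us which ones they are. Finally, for each cell, record the places of its bad pushes and bad pops in the segment's portion of their strips. By (a), the number of possible records for a segment is at most
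\[ B_m\,(s+1)^{m+1}\,(s+1)^{2m(m+1)} . \]

The records of all the segments determine the enlarged staircase. They give the order of the pushes and pops in every strip, and the pairing of all letters that are not loose. In the stack word of a cell, the loose pops of a segment precede its loose pushes. So the stack rule determines how the loose letters are paired.

There are at most $\lceil2(1+2/m)N/s\rceil$ segments. Since $m^2\log(s+1)/s$ and $h(1/m)$ are both $O(\log m/m)$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem.step3}
Let $k=m^2$ and $n=(k+m)s$. Then $B_m\le(s+1)^{2m+1}|S_n(4231)|^{1/(2k)}$.
\end{lemma}

\begin{proof}
The \emph{type} of a slab is the list of its cell sizes and of the numbers $h_0,\ldots,h_m$ of marks in its strips. Some type is shared by at least $B_m/(s+1)^{2m+1}$ slabs of length at most $s$. Choose any slabs $P_1,\ldots,P_k,Q_1,\ldots,Q_k$ of this type. For $1\le u\le m$, let each of $P_{k+u}$ and $Q_{k+u}$ be the slab with no points, with $h_j$ marks in strip $j$ for each $j\ge u$, and with no other marks.

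Lower the indices of all cells and strips in the $Q$'s by one. Then concatenate
\[ P_1,\ldots,P_{k+m},\ Q_1,\ldots,Q_{k+m} \]
strip by strip, obtaining cells indexed by $0,\ldots,m$. We turn the marks into the letters of \emph{new} points. The marks in strip $j$ of the $P$'s become pushes of cell $j$, and the marks in strip $j-1$ of the shifted $Q$'s become pops of cell $j$. Thus cell $j$ receives $h_j$ pushes from each of $P_1,\ldots,P_{k+j}$ and $h_j$ pops from each of $Q_1,\ldots,Q_{k+j}$. We pair them by the stack rule, so that
\begin{equation}\label{eq.pair}
 \text{a new point of cell $j$ that is pushed in $P_t$ is popped in $Q_{k+j+1-t}$.}
\end{equation}

We check that the result is admissible. No mark lies between two points of which one covers the other. So each new letter can be inserted into the stack word of its cell at a moment when no old point is on the stack. Hence (S1) holds. An old point covers only old points of its own slab. A new point covers only points whose letters lie in the slabs from that of its push to that of its pop.

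Suppose that $y<x'<y'<x$ violates (S2) in strip $j$. If $x'$ is old, then $x$ is an old point of the same slab. The letter of $y'$ lies between them, so it was not a mark. Then $y'$ and $y$ are also old points of that slab, which contradicts its admissibility. The same argument applies if $y'$ is old.

So $x'$ and $y'$ are both new, pushed in $P_t$ and $P_{t'}$, say. The pop of $y$ occurs no earlier than $P_{t'}$ and precedes the push of $x'$, so $t'\le t$. By (\ref{eq.pair}), the pop of $y'$ occurs in $Q_{k+j+2-t'}$, while the push of $x$ occurs no later than $Q_{k+j+1-t}$. Since $y'<x$, this gives $t'\ge t+1$, a contradiction.

After shifting indices we have a $4231$-avoiding permutation with at most $(k+m)s=n$ points. Its size, its cell sizes, and the extent of each slab in each strip depend only on the type. The marks are exactly the letters whose partners lie in a different slab. So the permutation determines the $2k$ chosen slabs, and
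\[ \bigl(B_m/(s+1)^{2m+1}\bigr)^{2k}\le|S_n(4231)|. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.lower}]
First let $n=m^5+m^4$, so that $1/(ks)=(1+1/m)/n$ in Lemma \ref{lem.step3}. Lemmas \ref{lem.step1}--\ref{lem.step3} and (R1) give
\[ \log\Lambda\;\le\;\frac{\log|S_n(4231)|}{n}+O\Bigl(\frac{\log m}{m}\Bigr), \]
which is the required bound for these $n$. Consecutive values of $m^5+m^4$ differ by $O(m^4)$, and $|S_n(4231)|$ is nondecreasing. So the bound holds for all $n\ge2$ after increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.two}]
Only the lower bound remains. Let $\rho_i=1\ominus\gamma_i\ominus1$, which is $21$ or $4231$. By (R2), the numbers $p_i=\sqrt{L(\rho_i)/L(\tau)}$ add up to $1$. Put
\[ b=\lceil n^{5/6}\rceil,\qquad t=\lfloor n/b\rfloor,\qquad b_i=\lfloor p_ib\rfloor,\qquad b'=b_1+\cdots+b_r . \]
For each $i\in[r]$ and $u\in[t]$, choose a block in $S_{b_i}(\rho_i)$. Give it colour $i$, and place it in row $u$ and column $u+i$ of a grid. Interleave arbitrarily the values of the blocks in each row and the positions of the blocks in each column. Distinct choices give distinct permutations of size $tb'\le n$.

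These permutations avoid $\tau$. The points of colour $i$ form a sum of blocks, so they avoid $\rho_i$. Moreover, if one point lies northwest of another, then its colour is no larger. Consider an occurrence of $\tau$, and let $z_0,\ldots,z_r$ be the points that play the displayed $1$'s. Suppose that $z_{i-1}$ has colour at least $i$. If $z_i$ had colour at most $i$, then the whole occurrence of $\rho_i$ from $z_{i-1}$ to $z_i$ would have colour $i$. So $z_i$ has colour at least $i+1$. By induction $z_r$ has colour at least $r+1$, which is impossible.

All $t$ rows, and $t-r+1$ of the columns, contain one block of each colour. By Stirling's formula, each of them can be interleaved in at least $b^{-C}\prod_ip_i^{-b_i}$ ways. We also have $\prod_iL(\rho_i)^{b_i}p_i^{-2b_i}=L(\tau)^{b'}$. Theorem \ref{thm.lower} therefore gives
\[ |S_n(\tau)|\;\ge\;L(\tau)^{tb'}\exp\bigl(-Ctb^{4/5}\log b-Cb\bigr). \]
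Since $n-tb'=O(n^{5/6})$ and $tb^{4/5}=O(n^{5/6})$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{APV} M.~Albert, J.~Pantone and V.~Vatter, On the growth of merges and staircases of permutation classes, \emph{Rocky Mountain J. Math.} 49 (2019), 355--367.

\bibitem{An} Y.~Andr\'e, S\'eries Gevrey de type arithm\'etique, I, \emph{Ann. of Math.} 151 (2000), 705--740.

\bibitem{Arr} R.~Arratia, On the Stanley--Wilf conjecture for the number of permutations avoiding a given pattern, \emph{Electron. J. Combin.} 6 (1999), N1.

\bibitem{BWX} J.~Backelin, J.~West and G.~Xin, Wilf-equivalence for singleton classes, \emph{Adv. in Appl. Math.} 38 (2007), 133--148.

\bibitem{BGJL} N.~R.~Beaton, A.~J.~Guttmann, I.~Jensen and G.~F.~Lawler, Compressed self-avoiding walks, bridges and polygons, \emph{J. Phys. A} 48 (2015), 454001.

\bibitem{BBEP} D.~Bevan, R.~Brignall, A.~Elvey Price and J.~Pantone, A structural characterisation of Av(1324) and new bounds on its growth rate, \emph{European J. Combin.} 88 (2020), 103115.

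\bibitem{Bo05} M.~B\'ona, The limit of a Stanley--Wilf sequence is not always rational, and layered patterns beat monotone patterns, \emph{J. Combin. Theory Ser. A} 110 (2005), 223--235.

\bibitem{Bo07} M.~B\'ona, New records in Stanley--Wilf limits, \emph{European J. Combin.} 28 (2007), 75--85.

\bibitem{Bo22} M.~B\'ona, Nonrationality and principal permutation classes: the remaining case, arXiv:2203.11916.

\bibitem{Bo26} M.~B\'ona, Strict inequalities for Stanley--Wilf limits, arXiv:2611.38547.

\bibitem{BFW} J.~Borga, V.~F\'eray and P.~Winkler, Permutons, arXiv:2611.12104.

\bibitem{Br} R.~Brignall, Shuffle automata and the growth of 1324-avoiding permutations, arXiv:2610.02535.

\bibitem{CJS} A.~Claesson, V.~Jel\'{\i}nek and E.~Steingr\'{\i}msson, Upper bounds for the Stanley--Wilf limit of 1324 and other layered patterns, \emph{J. Combin. Theory Ser. A} 119 (2012), 1680--1691.

\bibitem{CCGI} N.~Clisby, A.~R.~Conway, A.~J.~Guttmann and Y.~Inoue, Classical length-5 pattern-avoiding permutations, \emph{Electron. J. Combin.} 29 (2022).

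\bibitem{CG} A.~R.~Conway and A.~J.~Guttmann, On 1324-avoiding permutations, \emph{Adv. in Appl. Math.} 64 (2015), 50--69.

\bibitem{CGZ} A.~R.~Conway, A.~J.~Guttmann and P.~Zinn-Justin, 1324-avoiding permutations revisited, \emph{Adv. in Appl. Math.} 96 (2018), 312--333.

\bibitem{FR} S.~Fischler and T.~Rivoal, On the values of $G$-functions, \emph{Comment. Math. Helv.} 89 (2014), 313--341.

\bibitem{GP} S.~Garrabrant and I.~Pak, Pattern avoidance is not P-recursive, arXiv:1505.06508.

\bibitem{Ho} W.~Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.

\bibitem{JV} V.~Jel\'{\i}nek and P.~Valtr, Splittings and Ramsey properties of permutation classes, \emph{Adv. in Appl. Math.} 63 (2015), 41--67.

\bibitem{Kn} D.~E.~Knuth, \emph{The Art of Computer Programming}, Vol.~1, Addison-Wesley, 1968.

\bibitem{MT1} N.~Madras and J.~M.~Troyka, Bounded affine permutations I. Pattern avoidance and enumeration, arXiv:2003.00267.

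\bibitem{MT2} N.~Madras and J.~M.~Troyka, Bounded affine permutations II. Avoidance of decreasing patterns, arXiv:2008.06406.

\bibitem{MaT} A.~Marcus and G.~Tardos, Excluded permutation matrices and the Stanley--Wilf conjecture, \emph{J. Combin. Theory Ser. A} 107 (2004), 153--160.

\bibitem{NZ} J.~Noonan and D.~Zeilberger, The enumeration of permutations with a prescribed number of ``forbidden'' patterns, \emph{Adv. in Appl. Math.} 17 (1996), 381--407.

\bibitem{No} C.~C.~Norton, A new lower bound for the growth rate of Av(1324), arXiv:2608.20292.

\bibitem{Re} A.~Regev, Asymptotic values for degrees associated with strips of Young diagrams, \emph{Adv. Math.} 41 (1981), 115--136.

\end{thebibliography}

\end{document}
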